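\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\renewcommand{\mod}{\opname{mod}\nolimits}
\renewcommand{\hom}{\opname{hom}}
\renewcommand{\ker}{\opname{ker}}
\newcommand{\proj}{\opname{proj}}
\newcommand{\inj}{\opname{inj}}
\newcommand{\cok}{\opname{cok}}
\newcommand{\add}{\opname{add}}
\newcommand{\thick}{\opname{thick}}
\newcommand{\per}{\opname{per}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\ext}{\opname{ext}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\Stab}{\opname{Stab}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
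\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cu}{{\mathcal U}}
\newcommand{\cv}{{\mathcal V}}
\newcommand{\cw}{{\mathcal W}}
\numberwithin{equation}{section}

\begin{document}

\title[Algebras with radical square zero]{Silting objects and stability conditions for algebras with radical square zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a finite-dimensional algebra with radical square zero, with arbitrary loops and oriented cycles in its quiver. We prove that the space of stability conditions on its bounded derived category is contractible, and that every presilting complex over $\Lambda$ is a direct summand of a silting complex. Both results rest on a classification of silting objects for positively graded path algebras.\\
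{\bf Keywords:} stability condition, silting object, $t$-structure, radical square zero, graded quiver.\\
{\bf MSC 2020:} 16E35, 16G20, 16E45, 18G80.
\end{abstract}

\maketitle

\section{Introduction}

Stability conditions and silting objects are the two main sources of bounded $t$-structures on the derived category of a finite-dimensional algebra $\Lambda$. This paper deals with one basic question on each of them.
\begin{enumerate}
\item Is the space $\Stab(\cd^b(\mod\Lambda))$ of stability conditions contractible? This is the case of algebras in a question of Bridgeland \cite{Bridgeland09}.
\item Is every presilting object of $\ch^b(\proj\Lambda)$ a direct summand of a silting object? This was asked by Br\"ustle and Yang \cite[Question 3.13]{BrustleYang13}.
\end{enumerate}
Both answers are positive for silting-discrete algebras \cite{PSZ18,AMY19,AiharaMizuno17}, see also \cite{QiuWoolf18}. For hereditary algebras, (2) has a positive answer \cite{BrustleYang13,DaiFu22}; (1) was settled for the Kronecker quivers and the acyclic triangle in \cite{DK16,DK19}, and connectedness is the subject of \cite{OtaniWu25}. In general the answers are negative. Spaces of stability conditions can be disconnected \cite{CHS25,Nordskova26} and can have non-contractible components \cite{CHQY26}, and Liu and Zhou \cite{LiuZhou23} found a counterexample to (2) with $\rad^3\Lambda=0$.

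\smallskip
We answer both questions for all algebras with $\rad^2\Lambda=0$. If the quiver of such an algebra has an oriented cycle, then $\cd^b(\mod\Lambda)$ is not the derived category of a hereditary abelian category. If it has a double arrow, then $\Lambda$ is not silting-discrete. Most of these algebras are therefore beyond the positive results above.

\begin{theorem*}[{\bf \ref{c:main}}]
Let $\Lambda$ be a finite-dimensional algebra with $\rad^2\Lambda=0$. Then
\begin{itemize}
\item[(a)] $\Stab(\cd^b(\mod\Lambda))$ is contractible;
\item[(b)] every presilting object of $\ch^b(\proj\Lambda)$ is a direct summand of a silting object;
\item[(c)] every bounded $t$-structure on $\cd^b(\mod\Lambda)$ is a Happel--Reiten--Smal\o{} tilt of an algebraic one.
\end{itemize}
\end{theorem*}

By the example of Liu and Zhou, the exponent $2$ is optimal in (b). The theorem is deduced from results on graded quivers, the main ones being the following. Lattices and their layers are defined in Section~\ref{s:lattice}.

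\begin{theorem*}[{\bf \ref{t:silting}} and {\bf \ref{t:contractible}}]
Let $Q$ be a finite quiver with all arrows in positive degrees, and view $A=kQ$ as a dg algebra with trivial differential. The basic silting objects of $\cd_{fd}(A)$ are in bijection with the pairs formed by a lattice of graded $A$-modules and a basic tilting object of its layer, and every presilting object of $\cd_{fd}(A)$ can be completed. The space $\Stab(\per(A))$ is contractible.
\end{theorem*}

Our starting point is the idea of Yang \cite{Yang20} to trade an algebra for a positively graded one, whose indecomposable projective modules form a simple-minded collection and generate a heart given by the quadratic dual. Here this heart is $\mod\Lambda$ when all arrows have degree $1$. What we gain is that the canonical co-aisle becomes a Serre subcategory of a hereditary category of graded modules. It can then be intersected with any other co-aisle without losing finiteness. This lets us shorten the range of phases of $A$ by one unit at a time, until all stability conditions in a compact family have the quadratic heart.

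Several other ingredients are borrowed. The description of $\cd^b(\mod\Lambda)$ by graded representations goes back to \cite{BautistaLiu17,BekkertDrozd09}. Passing from a $t$-structure to wide subcategories is the method of Stanley and van Roosmalen \cite{SvR19} for hereditary categories. Lemma~\ref{l:ray} is a form of Li's convexity of the fibres of the real reduction \cite{Li25}. Shortening the range of phases is the strategy of \cite{BDL23} for spherical objects.

\smallskip
Section~\ref{s:preliminary} collects the facts we need on graded path algebras, wide subcategories and stability conditions. Silting objects are classified in Section~\ref{s:lattice}, contractibility is proved in Section~\ref{s:stability}, and Section~\ref{s:example} contains examples.

\smallskip
The base field $k$ is algebraically closed. Modules are right modules, and subcategories are full, additive and closed under isomorphisms.

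\section{Preliminaries}\label{s:preliminary}

Until the end of Section~\ref{s:stability}, $Q$ is a finite quiver with $n$ vertices and with all arrows in positive degrees, and $A=kQ$.

\subsection{Graded modules}
Let $\ca$ be the category of finitely presented $\mathbb{Z}$-graded $A$-modules. It is a Hom-finite hereditary abelian category. We write $\hom$ and $\ext$ for $\Hom_\ca$ and $\Ext^1_\ca$; the functor $\ext$ is right exact in each variable. We write $X\perp Y$ if $\hom(X,Y)=0=\ext(X,Y)$, and form perpendicular categories $\cu^\perp$ and ${}^\perp\cu$ with respect to this relation. The degree shift is given by $X(1)_j=X_{j+1}$, so that $\hom(A(-j),X)=X_j$.

Let $\ca_{\geq m}$ and $\ca_{<m}$ be the Serre subcategories of modules concentrated in degrees $\geq m$ and $<m$. Every $X$ fits into an exact sequence
\[0\to X_{\geq m}\to X\to X_{<m}\to 0\]
with $X_{\geq m}\in\ca_{\geq m}$ and with $X_{<m}\in\ca_{<m}$ finite-dimensional. We have $\ca_{\geq m}^\perp=\ca_{<m}$. For $\cu\subseteq\ca$ put $\cu_{<m}=\cu\cap\ca_{<m}$. The category $\ca_{\geq l}\cap\ca_{<m}$ is the module category of a finite acyclic quiver with vertex set $Q_0\times\{l,\ldots,m-1\}$.

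\subsection{The perfect derived category}
Put $\cd=\per(A)$, and write $\Hom$ for morphisms in $\cd$. A graded module is a dg module with trivial differential, and then $\Sigma X=X(1)$. The following is well known, see \cite{KYZ09}.

\begin{lemma}\label{l:uct}
Every object of $\cd$ is isomorphic to its cohomology, and the cohomologies which occur are exactly the objects of $\ca$. For $X,Y\in\ca$ we have
\begin{equation}\label{eq:uct}
\Hom(X,Y)=\hom(X,Y)\oplus\ext(X,Y(-1)),
\end{equation}
and taking cohomology is the projection to the first summand. The cone of $f\in\hom(X,Y)$ is $\cok f\oplus(\ker f)(1)$.
\end{lemma}
\begin{proof}
The cohomology $H$ of $X\in\cd$ lies in $\ca$, so it has a resolution $0\to F_1\to F_0\to H\to0$ by finitely generated projectives. The induced morphism $F_0\to X$ extends to a quasi-isomorphism from the cone of $F_1\to F_0$ to $X$. This cone is perfect and is also quasi-isomorphic to $H$. Applying $\Hom(-,Y)$ to the triangle $F_1\to F_0\to X\to\Sigma F_1$ gives \eqref{eq:uct}. The last claim follows by computing the cohomology of the cone.
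\end{proof}

We therefore identify the objects of $\cd$ and of $\ca$. Kernels, images and quotients are always taken in $\ca$. The finite-dimensional modules form the thick subcategory $\cd_{fd}=\cd_{fd}(A)$ generated by the simple modules $S_i$. An object $T$ of $\cd_{fd}$ is \emph{presilting} if $\Hom(T,T(j))=0$ for $j\geq1$, and \emph{silting} if moreover $\thick(T)=\cd_{fd}$. A bounded $t$-structure is \emph{algebraic} if its heart is a length category.

\begin{theorem}\label{t:yang}
\emph{(\cite{Schnuerer11,KellerNicolas13}, \cite[Theorem 4.1]{Yang20})}
The modules $P_i=e_iA$ are the simple objects in the heart of an algebraic $t$-structure on $\cd$. This heart is the category of finite-dimensional modules over the quadratic dual of $A$.
\end{theorem}

In particular the $P_i$ form a basis of $K_0(\cd)$. The co-aisle of this $t$-structure consists of the $X$ with $\Hom(A(j),X)=0$ for $j\geq1$, so it is $\ca_{\geq0}$. Thus $\ca_{\geq m}$ is obtained from the $A(-j)$, $j\geq m$, by extensions in $\cd$ and direct summands.

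\begin{proposition}\label{p:models}
\begin{itemize}
\item[(a)] Let $\Lambda$ be a finite-dimensional algebra with $\rad^2\Lambda=0$. For a suitable $Q$ with all arrows in degree $1$ there is a triangle equivalence $\cd^b(\mod\Lambda)\simeq\cd$ which restricts to $\ch^b(\inj\Lambda)\simeq\cd_{fd}$.
\item[(b)] Let $Q'$ be a finite acyclic quiver with an arbitrary grading. Then $\per(kQ')\simeq\cd=\cd_{fd}$ for a suitable $Q$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) We may assume that $\Lambda$ is basic. The module $S=\Lambda/\rad\Lambda$ generates $\cd^b(\mod\Lambda)$. Its derived endomorphism algebra is computed by the bar resolution. It is the tensor algebra of the dual of $\rad\Lambda$, placed in degree $1$, and the differential vanishes because $\rad^2\Lambda=0$. By \cite{Keller94}, $\mathbf{R}\!\Hom_\Lambda(S,-)$ is the required equivalence. It takes the indecomposable injectives to the $S_i$.

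(b) As in the proof of \cite[Theorem 4.3]{Yang20}, replace each indecomposable projective by a shift $\Sigma^{t_i}e_ikQ'$. This changes the degree of an arrow by the difference of the $t_i$ at its ends. Since $Q'$ is acyclic, all degrees can be made positive.
\end{proof}

\subsection{Wide subcategories}
A subcategory is \emph{wide} if it is closed under kernels, cokernels and extensions. A wide subcategory of $\ca$ is \emph{finitary} if it is a length category with a generator, or equivalently with a cogenerator. It is then equivalent to $\mod H$ for a finite-dimensional hereditary algebra $H$, and its \emph{rank} is the number of its simple objects. Serre subcategories of finitary categories are finitary. An object without self-extensions is called \emph{rigid}.

\begin{proposition}\label{p:hereditary}
Let $H$ be a finite-dimensional hereditary algebra.
\begin{itemize}
\item[(a)] \emph{(\cite{GeigleLenzing91,HuberyKrause16})} The finitary wide subcategories $\cu$ of $\mod H$ are those generated by exceptional sequences. For such $\cu$, the categories $\cu^\perp$ and ${}^\perp\cu$ are finitary, ${}^\perp(\cu^\perp)=\cu$, and $\cu$ has smaller rank than $\mod H$ unless it equals $\mod H$. Every module $X$ admits an exact sequence
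\begin{equation}\label{eq:five}
0\to X^{-1}\to X'\to X\to X^0\to X''\to 0
\end{equation}
with $X',X''\in\cu$ and $X^{-1},X^0\in\cu^\perp$. Every morphism from $X$ to an object of $\cu^\perp$ factors through $X^0$.
\item[(b)] \emph{(\cite{Bongartz81})} If $N$ is rigid, there is an exact sequence $0\to H\to N'\to N^r\to0$ such that $N\oplus N'$ is a tilting module.
\item[(c)] \emph{(\cite{AIR14})} If $N$ is rigid, the class $\cg=\{X\mid\Hom_H(N,X)=0\}$ contains a module $I$ such that $\Ext^1_H(\cg,I)=0$ and every module in $\cg$ embeds into a power of $I$.
\item[(d)] \emph{(\cite{KoenigYang14,AIR14})} If the Happel--Reiten--Smal\o{} heart of a torsion pair $(\ct,\cg)$ in $\mod H$ is a length category, then $\ct$ consists of the quotients of the powers of a rigid module.
\end{itemize}
\end{proposition}

\subsection{Stability conditions}
We refer to \cite{Bridgeland07} for the definition of a stability condition $\sigma=(Z,\cp)$. Fix a norm on $K_0(\cd)\otimes\mathbb{R}$. We always require the support property: there is $\kappa>0$ with $|Z(X)|\geq\kappa\|X\|$ for all semistable $X$. For an interval $J$, the category $\cp(J)$ consists of the objects whose Harder--Narasimhan factors have phases in $J$; we abbreviate $\cp(-\infty,c)$ to $\cp(<c)$, and so on. The category $\cp(<c)$ is the co-aisle of a bounded $t$-structure.

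The space $\Stab(\cd)$ is a metrisable complex manifold, and $\sigma\mapsto Z$ is a local homeomorphism. The highest and lowest phases of an object vary continuously with $\sigma$, uniformly in the object. The group $\mathbb{R}$ acts continuously on $\Stab(\cd)$ by translating all phases.

\begin{theorem}\label{t:bms}
\emph{(\cite[Proposition A.5]{BMS16})}
Let $q$ be a real quadratic form on $K_0(\cd)\otimes\mathbb{R}$ which is non-negative on all $\sigma$-semistable objects. Every path of central charges which starts at $Z$, and along which $q$ is negative definite on the kernel, lifts to a path in $\Stab(\cd)$ starting at $\sigma$.
\end{theorem}

\section{Lattices and silting objects}\label{s:lattice}

A \emph{lattice} is a wide subcategory $\cv$ of $\ca$ such that $\cv(-1)\subseteq\cv$ and such that, for all large $m$,
\begin{itemize}
\item[$\cdot$] $\ca_{\geq m}\subseteq\cv\subseteq\ca_{\geq-m}$,
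\item[$\cdot$] $\cv_{<m}$ is finitary.
\end{itemize}
Its \emph{layer} is $\cb_\cv=\cv\cap\cv(-1)^\perp$. For large $m$ we have $X\in\cv$ if and only if $X_{<m}\in\cv$, and $\cb_\cv$ is the right perpendicular category of $\cv(-1)_{<m}$ in $\cv_{<m}$. Hence the layer consists of finite-dimensional modules and is the module category of a finite-dimensional hereditary algebra.

\subsection{The classification}

\begin{proposition}\label{p:layer}
Let $\cv$ be a lattice and $T$ a tilting object of $\cb_\cv$.
\begin{itemize}
\item[(a)] If $X\in\cv$ and $\ext(X,T)=0$, then $\Hom(X,T(j))=0$ for all $j\geq1$.
\item[(b)] $T$ is a silting object of $\cd_{fd}$.
\item[(c)] $\cv=\{X\in\ca\mid X\perp T(j)\text{ for all }j\geq1\}$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) By \eqref{eq:uct} we have $\Hom(X,T(j))=\hom(X(-j),T)\oplus\ext(X(1-j),T)$. Now use $\cv(-1)\perp T$.

(b) By (a), $T$ is presilting. Being tilting, it generates $\cb_\cv$, so $\thick(T)$ contains every $\cb_\cv(p)$. A finite-dimensional module $X$ lies in $\cv(p)\cap\cv(q)^\perp$ for some $p\geq q$. We show $X\in\thick(T)$ by induction on $p-q$. If $p=q$, then $X=0$. Otherwise take the sequence \eqref{eq:five} for $\cv(p-1)_{<m}\subseteq\cv(p)_{<m}$ with $m$ large. The terms $X^{-1}$ and $X^0$ lie in $\cb_\cv(p)\subseteq\cv(q)^\perp$. As $\cv(q)^\perp$ is wide, $X'$ and $X''$ lie in $\cv(p-1)\cap\cv(q)^\perp$, and the induction hypothesis applies to them.

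(c) The inclusion $\subseteq$ is clear. Let $X$ belong to the right hand side, and suppose $X\in\cv(p)$ with $p\geq1$. Then $X\perp\cb_\cv(p)$. For large $m$ the same holds for $X_{<m}$, so $X_{<m}\in\cv(p-1)$ by Proposition~\ref{p:hereditary}(a). Hence $X\in\cv(p-1)$, and we conclude by induction.
\end{proof}

\begin{theorem}\label{t:silting}
Every presilting object of $\cd_{fd}$ is a direct summand of a silting object. The assignment $(\cv,T)\mapsto T$ is a bijection from the pairs consisting of a lattice $\cv$ and a basic tilting object $T$ of $\cb_\cv$ to the basic silting objects of $\cd_{fd}$, both up to isomorphism.
\end{theorem}
\begin{proof}
Let $M$ be presilting. After a shift, $M\in\ca_{\geq0}$. By \eqref{eq:uct}, $M$ is rigid and $M\perp M(j)$ for $j\geq1$. Put
\[\cv=\{X\in\ca_{\geq0}\mid X\perp M(j)\text{ for all }j\geq1\}.\]
This is a wide subcategory with $\cv(-1)\subseteq\cv$. Choose $l$ with $M\in\ca_{<l}$. Then $\ca_{\geq l}\subseteq\cv$, and the conditions with $j>l$ are automatic. The indecomposable summands of a rigid module can be ordered into an exceptional sequence, so the same is true for the summands of $M(1),\ldots,M(l)$ together. For $m\geq l$ their left perpendicular category in $\ca_{\geq-l}\cap\ca_{<m}$ is therefore finitary. It contains $\cv_{<m}$ as a Serre subcategory. Thus $\cv$ is a lattice.

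We have $M\in\cv$ and $\cv(-1)\perp M$, so $M$ is a rigid object of $\cb_\cv$. It is a summand of a tilting object $T$ of $\cb_\cv$, and $T$ is silting by Proposition~\ref{p:layer}(b).

If $M$ is itself silting, then $\add M=\add T$ by \cite[Theorem 2.18]{AiharaIyama12}. Hence the assignment is surjective. It is injective by Proposition~\ref{p:layer}(c).
\end{proof}

\subsection{The lattice of a $t$-structure}
For $\cf\subseteq\ca$, let $\langle\cf\rangle$ be the class of cokernels of morphisms between objects of $\cf$. The next lemma is essentially in \cite{SvR19}. It uses only that $\ca$ is hereditary, so its dual holds as well.

\begin{lemma}\label{l:wide}
Let $\cf\subseteq\ca$ be closed under kernels, extensions and direct summands. Then $\cf$ is closed under images, $\langle\cf\rangle$ is wide, and $\cf$ is closed under subobjects in $\langle\cf\rangle$.
\end{lemma}
\begin{proof}
Let $X\to Y$ be a morphism in $\cf$ with image $I$ and cokernel $C$. Lift the class of $Y$ along the surjection $\ext(C,X)\to\ext(C,I)$ to an extension $E$. This gives an exact sequence $0\to X\to I\oplus E\to Y\to0$, so $I\in\cf$. Hence the objects of $\langle\cf\rangle$ are the quotients $Y/X$ with $X\subseteq Y$ in $\cf$.

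Let $g\colon Y\to Y'/X'$ be a morphism with $Y,X',Y'\in\cf$. The pullback $E$ of $g$ and $Y'\to Y'/X'$ is an extension of $Y$ by $X'$, so $E\in\cf$. The morphisms $g$ and $E\to Y'$ have the same kernel and cokernel. Thus $\ker g\in\cf$ and $\cok g\in\langle\cf\rangle$. It follows that $\langle\cf\rangle$ is closed under kernels and cokernels, and that $\cf$ is closed under subobjects in $\langle\cf\rangle$.

Finally, pull an extension $M$ of $Y'/X'$ by $Y/X$ back to $Y'$ and lift it along the surjection $\ext(Y',Y)\to\ext(Y',Y/X)$. This presents $M$ as the quotient of an extension of $Y'$ by $Y$ modulo an extension of $X'$ by $X$.
\end{proof}

Let $\cc$ be the co-aisle of a bounded $t$-structure on $\cd$, so that $\cc(-1)\subseteq\cc$. Put
\[\cf=\cc\cap\ca_{\geq0}\qquad\text{and}\qquad\cv=\langle\cf\rangle.\]
Both $\cc$ and $\cf$ are closed under extensions in $\cd$, direct summands and $\Sigma^{-1}$. By Lemma~\ref{l:uct} they are closed under kernels, so Lemma~\ref{l:wide} applies to both. Since $A(-j)\in\cc$ for large $j$, we have $\ca_{\geq m-1}\subseteq\cf$ for large $m$. For such $m$, the triangle $X\to X_{<m}\to X_{\geq m}(1)$ shows that $X\in\cf$ implies $X_{<m}\in\cf$.

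\begin{lemma}\label{l:lattice}
\begin{itemize}
\item[(a)] $\cv$ consists of the objects of $\cf(1)$ which are quotients of objects of $\cf$. In particular $\cv(-1)\subseteq\cf\subseteq\cv$.
\item[(b)] The cokernel of a morphism from an object of $\cv(-1)$ to an object of $\cf$ lies in $\cf$.
\item[(c)] $\cv_{<m}$ is finitary whenever $\ca_{\geq m-1}\subseteq\cf$. Hence $\cv$ is a lattice.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $0\to X\to Y\to M\to0$ be exact with $Y\in\cf$. The triangles $Y(-1)\to M(-1)\to X$ and $M(-1)\to X\to Y$ show that $X\in\cf$ if and only if $M(-1)\in\cf$.

(b) The cokernel is also the cokernel of some $Y(-1)\to X$ with $X,Y\in\cf$. So it is a summand of the cone, which is an extension of $Y$ by $X$ in $\cd$.

(c) Let $P=\bigoplus_{0\leq j<m}A(-j)$ and let $P\to G$ be its truncation into $\cc$. Every $X\in\cf_{<m}$ is a quotient of a power of $P$. The quotient map factors in $\cd$ through a power of $G$, so $X$ is a quotient of a power of $G$, by taking cohomology.

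Among the module maps from $G$ to objects of $\cf_{<m}$, choose one whose image $G'$ has maximal dimension; the dimension is at most $\dim G_{<m}$. By maximality every such map factors through $G'$. As $\cc$ is closed under images, $G'\in\cf_{<m}$. Every object of $\cv_{<m}$ is a quotient of an object of $\cf_{<m}$, so $G'$ is a generator of $\cv_{<m}$.
\end{proof}

\begin{proposition}\label{p:inside}
Let $I\in\cf$ be finite-dimensional and rigid, with $\ext(\cv(-1),I)=0$. Then $\cb_\cv$ has a tilting object $T$ with $T\in\cf$ and $\ext(I,T)=0$.
\end{proposition}
\begin{proof}
Take $m$ large and use the sequences \eqref{eq:five} for $\cv(-1)_{<m}\subseteq\cv_{<m}$. For $X\in\cf_{<m}$, the object $X^0$ is an extension of $X''\in\cv(-1)$ by $\cok(X'\to X)$. So $X^0\in\cf$ by Lemma~\ref{l:lattice}(a) and (b). A projective generator $P$ of $\cb_\cv$ is a quotient of some such $X$. It is then a quotient, hence a summand, of $X^0$. Thus $P\in\cf$.

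Now let $K$ be the image of $I'\to I$, and put $N=I/K$. The object $K$ lies in $\cf$ and is a quotient of an object of $\cf(-1)$. So $K\in\cv(-1)$ by Lemma~\ref{l:lattice}(a), and therefore
\begin{equation}\label{eq:N}
\ext(I,B)\cong\ext(N,B)\quad\text{for all }B\in\cb_\cv.
\end{equation}
As $N$ is a quotient of $I$, we have $\ext(I'',N)=0$. Hence $I''$ is a summand of $I^0$ and lies in $\cv(-1)\cap\cb_\cv=0$. Thus $N=I^0\in\cb_\cv\cap\cf$. It is rigid by \eqref{eq:N}, since $\ext(I,N)$ is a quotient of $\ext(I,I)$.

Take $0\to P\to N'\to N^r\to0$ as in Proposition~\ref{p:hereditary}(b). Then $T=N\oplus N'$ lies in $\cf$, and $\ext(I,T)=0$ by \eqref{eq:N}.
\end{proof}

\section{Contracting the space of stability conditions}\label{s:stability}

For an integer $\ell\geq0$, consider the open subset
\[O_\ell=\{\sigma=(Z,\cp)\in\Stab(\cd)\mid A\in\cp(-1,\ell)\}.\]
We will deform compact families in $O_\ell$ into $O_{\ell-1}$. The direction of the deformation is supplied by a silting object.

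\subsection{A silting object adapted to a stability condition}

\begin{proposition}\label{p:adapted}
Let $\sigma\in O_\ell$ with $\ell\geq1$. There are $\delta\in(0,\frac12)$ and a silting object $T$ of $\cd_{fd}$ such that
\begin{itemize}
\item[(i)] $T$ is concentrated in degrees $0,\ldots,\ell-1$;
\item[(ii)] $T\in\cp(<1-\delta)$;
\item[(iii)] $\Hom(X,T(j))=0$ for all $X\in\cp(<\delta)$ and $j\geq1$.
\end{itemize}
\end{proposition}
\begin{proof}
For $0<c\leq1$ put $\cf_c=\cp(<c)\cap\ca_{\geq0}$ and $\cv_c=\langle\cf_c\rangle$. Fix $m\geq1$ with $\ca_{\geq m-1}\subseteq\cp(<0)$. By Lemma~\ref{l:lattice}(c), the categories $(\cv_c)_{<m}$ form a chain of finitary wide subcategories. Their ranks stabilise as $c\to0$, so for all small $c$ the lattice $\cv_c$ is one and the same lattice $\cu$. Since $\cv_c\subseteq\cp(<1+c)$, we get
\[\cu\subseteq\cp(\leq1).\]
For small $c$ we also have $A(1)\in\cp(\geq c)$, whence $\cp(<c)\subseteq\ca_{\geq0}$. From now on we fix a small $c$, so that $\cf_c=\cp(<c)$ and $\cv_c=\cu$. The objects of phase exactly $1$ need separate treatment. Put $\ct=\cu\cap\cp(1)$.

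\smallskip
Step 1: \emph{Let $X\in\cu$, and let $Y\to X\to X'\to\Sigma Y$ be the triangle with $Y\in\cp(1)$ and $X'\in\cp(<1)$. Then $Y\in\ct$. Moreover, $X\in\cp(<1)$ if and only if $\hom(\ct,X)=0$.}

Taking cohomology gives an exact sequence $X'(-1)\to Y\to X\to X'$. Its terms lie in $\cf_c(1)$, and hence so do the images of its maps. The images of the first and third maps are quotients of objects of $\cf_c$, so they lie in $\cu$ by Lemma~\ref{l:lattice}(a). As $\cu$ is wide, $Y\in\cu$.

Next, $X$ is a quotient of some $G\in\cp(<c)$. So $\ext(Y,X(-1))$ is a quotient of $\ext(Y,G(-1))\subseteq\Hom(Y,G)=0$. Thus $\Hom(Y,X)=\hom(Y,X)$, and the second claim follows.

\smallskip
Step 2: \emph{There is a rigid $N\in\ct$ such that every object of $\ct$ is a quotient of a power of $N$.}

The cokernel of a morphism in $\ct$ lies in $\cu$ and is a summand of the cone, which lies in $\cp[1,2]$. So $\ct$ is closed under cokernels, as well as under extensions and summands. By the dual of Lemma~\ref{l:wide}, the kernels of epimorphisms in $\ct$ form a wide subcategory $\cw\subseteq\cu$, and $\ct$ is closed under quotients in $\cw$. An object of $\cw$ lies in $\cp[0,1]$ and has real central charge. So its Harder--Narasimhan factors have phase $0$ or $1$. In particular $\cw\cap\ca_{\geq m}=0$. The additive function $X\mapsto\dim X_{<m}$ then shows that $\cw$ is a length category.

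Let $E$ be a cogenerator of $\cu_{<m}$ and let $Y\to E$ be as in Step 1. For $X\in\ct$, a composite $X\to X_{<m}\hookrightarrow E^r$ factors through $Y^r$. The kernel of the resulting module map $X\to Y^r$ lies in $\cw\cap\ca_{\geq m}=0$. Hence $Y$ is a cogenerator of $\cw$, and $\cw$ is finitary.

Now $\ct$ is a torsion class in $\cw$, and by Step 1 its torsion-free class $\cg$ lies in $\cp(0)$.The heart obtained by tilting consists of extensions of objects of $\ct$ by shifts of objects of $\cg$. On it the additive function $-Z$ is positive, and by the support property it is bounded away from $0$ on non-zero objects. So this heart is a length category, and Proposition~\ref{p:hereditary}(d) provides $N$.

\smallskip
Step 3: \emph{Construction of $T$.}

The object $N_{<m}\in\cu_{<m}$ is rigid. Indeed, $\hom(N_{\geq m},N_{<m})=0$, so $\ext(N_{<m},N_{<m})$ embeds into $\ext(N,N_{<m})$, which is a quotient of $\ext(N,N)$. By Steps 1 and 2,
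\[\cg':=\cu_{<m}\cap\cp(<1)=\{X\in\cu_{<m}\mid\hom(N_{<m},X)=0\}.\]
By Proposition~\ref{p:hereditary}(c) there is $I\in\cg'$ such that $\ext(\cg',I)=0$ and every object of $\cg'$ embeds into a power of $I$. Note that $X\in\cu\cap\cp(<1)$ implies $X_{<m}\in\cg'$, by the choice of $m$.

Put $\cv=\cv_1$. We have $I\in\cf_1$. Since $\cf_1(-1)\subseteq\cf_c$, we have $\cv(-1)\subseteq\cu$, and Lemma~\ref{l:lattice}(a) gives $\cv(-1)\subseteq\cp(<1)$. As $\ca_{\geq m}\perp I$, it follows that $\ext(\cv(-1),I)=0$. By Propositions~\ref{p:inside} and~\ref{p:layer}, there is a silting object $T\in\cf_1$ which is tilting in $\cb_\cv$ and satisfies $\ext(I,T)=0$.

Since $T\in\cp(<1)$, condition (ii) holds for some $\delta\leq c$ with $\delta<\frac12$. We have $T\in\ca_{\geq0}$. Also $A(1-\ell)\in\cf_1$, so for $j\geq\ell$ we get $A(-j)\in\cv(-1)$ and $T_j=0$. This is (i). Finally let $X\in\cp(<c)$. Then $X\in\cv$, and $X_{<m}\in\cg'$ embeds into a power of $I$. Hence $\ext(X_{<m},T)=0$. As $X_{\geq m}\in\cv(-1)$, we obtain $\ext(X,T)=0$. Now (iii) follows from Proposition~\ref{p:layer}(a).
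\end{proof}

\subsection{Deforming the real part}

\begin{lemma}\label{l:ray}
Let $\sigma=(Z,\cp)$ be a stability condition and $0<\delta<\frac12$. Let $\lambda\colon K_0(\cd)\to\mathbb{R}$ be a homomorphism which is non-negative on the semistable objects with phase in $(-\delta,\delta)$. Then the ray $Z_t=Z+t\lambda$, $t\geq0$, lifts to a path $(Z_t,\cp_t)$ starting at $\sigma$. The categories $\cp_t(<j)$, $\cp_t(\leq j)$ and $\cp_t(>j)$, for $j\in\mathbb{Z}$, do not depend on $t$.
\end{lemma}
\begin{proof}
Fix $u>0$, let $\kappa$ be as in the support property, and for $C\geq1$ put
\[q(v)=\re Z(v)\cdot\re Z_u(v)+C(\im Z(v))^2-\kappa^2\|v\|^2.\]
Let $v$ be the class of a semistable object. If its phase is at distance less than $\delta$ from $\mathbb{Z}$, then $\re Z(v)\cdot\lambda(v)\geq0$, so $q(v)\geq|Z(v)|^2-\kappa^2\|v\|^2\geq0$. Otherwise $|\im Z(v)|\geq\kappa\sin(\pi\delta)\|v\|$, and $q(v)\geq0$ provided that $C$ is large enough, independently of $v$. For $0\leq t\leq u$ and $Z_t(v)=0$ we have
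\[q(v)=-t(u-t)\lambda(v)^2-\kappa^2\|v\|^2.\]
By Theorem~\ref{t:bms} the ray lifts on $[0,u]$, and $u$ was arbitrary.

For the last claim it suffices to compare $\cp=\cp_t$ and $\cp'=\cp_{t'}$ when highest and lowest phases differ by less than $\frac14$. Suppose that $X$ lies in $\cp(<0)$ but not in $\cp'(<0)$. Take the triangle $Y\to X\to X'$ in which $Y$ is the first Harder--Narasimhan factor for $\cp'$. Its phase lies in $[0,\frac14)$, so $\im Z(Y)\geq0$ and $Y\in\cp(>-\frac14)$. On the other hand $X'\in\cp(<\frac12)$, so $Y\in\cp(<0)$. This gives $\im Z(Y)<0$, a contradiction. By symmetry $\cp(<0)=\cp'(<0)$. The same argument gives $\cp(\leq0)=\cp'(\leq0)$, and this category determines $\cp(>0)$.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{t:contractible}
The space $\Stab(\per(A))$ is contractible.
\end{theorem}
\begin{proof}
If $\sigma\in O_0$, then the heart of Theorem~\ref{t:yang} is contained in $\cp(-1,0]$, and so equals it. Conversely, since this heart is a length category with simple objects $P_i$, any choice of the $Z(P_i)$ in the open lower half plane defines a unique point of $O_0$. So $O_0$ is a product of $n$ half planes and is contractible.

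Let $K$ be a sphere and let $x\mapsto\sigma_x=(Z_x,\cp_x)$ be a continuous map $K\to\Stab(\cd)$. After translating phases, its image lies in some $O_\ell$. We show that for $\ell\geq1$ it is homotopic to a map into $O_{\ell-1}$. It follows that every such map is null-homotopic, and the theorem follows since $\Stab(\cd)$ is a manifold.

Conditions (i)--(iii) of Proposition~\ref{p:adapted} persist in a neighbourhood of $\sigma$ if $\delta$ is halved. So there are a finite open cover $(K_s)$ of $K$, silting objects $T_s$ and one $\delta$ such that (i)--(iii) hold for $T_s$ and $\sigma_x$ whenever $x\in K_s$. Define
\[\lambda_s(X)=\sum_{j\in\mathbb{Z}}(-1)^j\dim\Hom(X,T_s(j)).\]
Call $X$ \emph{$s$-positive} if $\Hom(X,T_s(j))=0$ for all $j\neq0$. There is a constant $C>0$ such that
\begin{equation}\label{eq:positive}
\|X\|\leq C\lambda_s(X)\quad\text{for all $s$ and all $s$-positive $X$.}
\end{equation}
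Indeed, the Euler pairing of such an $X$ with each indecomposable summand of $T_s$ lies between $0$ and $\lambda_s(X)$. These summands generate $K_0(\cd_{fd})$ \cite[Theorem 2.27]{AiharaIyama12}, and the pairings with the $S_i$ are the coordinates of $X$ in the basis $(P_i)$.

Choose a partition of unity $(\rho_s)$ subordinate to $(K_s)$ and put $\lambda_x=\sum_s\rho_s(x)\lambda_s$. For $x\in K_s$, every object of $\cp_x(-\delta,\delta)$ is $s$-positive by (ii) and (iii). So Lemma~\ref{l:ray} lifts each ray $Z_x+t\lambda_x$ to a path $\sigma_{x,t}$. These lifts are jointly continuous in $(x,t)$, as they are lifts along a local homeomorphism of Hausdorff spaces. Fix $t>C\max_x\|Z_x\|$ and write $\sigma_{x,t}=(Z',\cp')$. By \eqref{eq:positive} we have:
\begin{itemize}
\item[($*$)] if $X$ is $\sigma_{x,t}$-semistable, and $s$-positive for all $s$ with $x\in K_s$, then $\re Z'(X)>0$.
\end{itemize}
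By Lemma~\ref{l:ray}, $A\in\cp'(-1,\ell)$. We claim that $A\in\cp'(-\frac12,\ell-\frac12)$. Below, $T=T_s$ for any $s$ with $x\in K_s$.

Suppose that the last Harder--Narasimhan factor $X$ of $A$ has phase in $(-1,-\frac12]$, and take the triangle $Y\to A\to X\to Y(1)$. Then $X\in\cp_x(<0)$ and $Y\in\cp_x(>-1)$. For $j\geq1$ we have $\Hom(X,T(j))=0$ by (iii). For $j\leq-1$ we have $\Hom(A,T(j))=T_j=0$ by (i) and $\Hom(Y(1),T(j))=0$ by (ii), so again $\Hom(X,T(j))=0$. Thus $X$ is $s$-positive. This contradicts ($*$).

Suppose that the first Harder--Narasimhan factor $X$ of $A(1-\ell)$ has phase in $[\frac12,1)$, and take the triangle $Y(-1)\to X\to A(1-\ell)\to Y$. Then $X\in\cp_x(>0)$ and $Y\in\cp_x(<1)$. For $j\leq-1$ we have $\Hom(X,T(j))=0$ by (ii). For $j\geq1$ we have $\Hom(A(1-\ell),T(j))=T_{\ell-1+j}=0$ by (i) and $\Hom(Y(-1),T(j))=0$ by (iii), so again $\Hom(X,T(j))=0$. This contradicts ($*$) as well.

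The claim is proved. Lowering all phases by $\frac12$ moves the family $\sigma_{x,t}$ into $O_{\ell-1}$.
\end{proof}

\begin{theorem}\label{c:main}
Let $\Lambda$ be a finite-dimensional algebra with $\rad^2\Lambda=0$.
\begin{itemize}
\item[(a)] $\Stab(\cd^b(\mod\Lambda))$ is contractible.
\item[(b)] Every presilting object of $\ch^b(\proj\Lambda)$ is a direct summand of a silting object. In particular it is silting as soon as it has as many non-isomorphic indecomposable summands as $\Lambda$.
\item[(c)] For every bounded $t$-structure on $\cd^b(\mod\Lambda)$, with co-aisle $\cc$, there is an algebraic $t$-structure whose co-aisle $\cc'$ satisfies $\Sigma^{-1}\cc\subseteq\cc'\subseteq\cc$.
\end{itemize}
\end{theorem}
\begin{proof}
The Nakayama functor identifies $\ch^b(\proj\Lambda)$ with $\ch^b(\inj\Lambda)$. So (a) and (b) follow from Proposition~\ref{p:models}(a) and Theorems~\ref{t:contractible} and~\ref{t:silting}. For the last part of (b), recall that all basic silting objects have the same number of summands \cite[Corollary 2.28]{AiharaIyama12}.

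(c) We work in $\cd$. After a shift $\cc\subseteq\ca_{\geq0}$, so $\cf=\cc$. Proposition~\ref{p:inside} with $I=0$ gives a tilting object $T\in\cc$ of $\cb_\cv$, which is silting. By \cite{KoenigYang14} and Auslander--Reiten duality, the conditions $\Hom(X,T(j))=0$ for $j<0$, respectively for $j>0$, define the aisle and the co-aisle $\cc'$ of an algebraic $t$-structure. Since $\cv(-1)\perp T$, we have $\cc(-1)\subseteq\cv(-1)\subseteq\cc'$. Since $T\in\cc$, the new aisle contains the old one, so $\cc'\subseteq\cc$.
\end{proof}

\section{Examples}\label{s:example}

\subsection{Algebras with oriented cycles}

\begin{example}
Let $\Lambda$ be the algebra with radical square zero whose quiver has two vertices, $p\geq2$ arrows in each direction, and any number of loops. It has infinite global dimension and is not gentle. It has the Kronecker algebra as a quotient, so it is not silting-discrete, and it is wild for $p\geq3$. By Theorem~\ref{c:main} its space of stability conditions is a contractible complex surface, and every indecomposable presilting complex has a complement.
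\end{example}

\begin{example}
Let all arrows of $Q$ have degree $1$, let $J\subseteq Q_0$, and let $\cv$ consist of the $X\in\ca_{\geq0}$ such that $X_0$ is supported on $J$. This is a lattice. Its layer consists of the modules supported on $J$ in degree $0$ and on $Q_0\setminus J$ in degree $1$. These are the representations of a bipartite quiver, so every tilting module over that quiver gives a silting complex over $\Lambda$. For $J=Q_0$ the layer is semisimple, and we obtain the injective cogenerator of $\Lambda$.
\end{example}

\subsection{Graded acyclic quivers}
By Proposition~\ref{p:models}(b), Theorems~\ref{t:silting} and~\ref{t:contractible} hold for $\per(kQ')$ whenever $Q'$ is acyclic, whatever its grading. Few of these categories are silting-discrete, see \cite{Fushimi26}.

\begin{example}
Let $\Gamma$ be given by two vertices, $p$ arrows $x_i\colon1\to2$ and $q$ arrows $y_j\colon2\to1$, with relations all $y_jx_i$. By \cite[Corollary 3.10]{LiuYang16}, it is derived equivalent to a graded Kronecker quiver with $p+q$ arrows in degrees $0$ and $-1$. So questions (1) and (2) have positive answers for $\Gamma$, although $\rad^2\Gamma\neq0$ when $p,q\geq1$.
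\end{example}

\subsection{Radical cube zero}

\begin{example}
Let $\Gamma$ be given by the quiver $1\rightrightarrows2\rightrightarrows3$, with arrows $x,y$ in each step, modulo $x^2$ and $y^2$. It has a presilting complex with no complement \cite{LiuZhou23}, and $\rad^3\Gamma=0$. So Theorem~\ref{c:main}(b) does not extend to this class. The quiver is gradable, so $\ch^b(\proj\Gamma)$ is the perfect derived category of a positively graded algebra by \cite[proof of Theorem 4.3]{Yang20}. Hence one cannot allow quadratic relations in Theorem~\ref{t:silting} either. We make no claim about Theorem~\ref{c:main}(a) for algebras with radical cube zero.
\end{example}

\end{document}
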